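# The Hartogs–Bochner theorem in projective space without global minimality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact connected Lipschitz hypersurface in $\mathbb P^n$, $n\ge2$. We prove that all continuous CR functions on $M$ extend holomorphically to one fixed side of $M$. No assumption on CR orbits or pseudoconcavity is made. This answers a question of Dwilewicz and Merker. We also prove that every compact lamination in $\mathbb P^n$ by complex manifolds of dimension greater than $n/2$ is a single compact leaf. It follows that every compact connected $C^2$ hypersurface in $\mathbb P^n$, $n\ge 3$, is globally minimal.

## 1. Introduction

Throughout, $n\ge2$ and $M\subset\mathbb P^n=P_n(\mathbb C)$ is a compact connected *Lipschitz hypersurface*. This means that $M$ is locally the graph of a Lipschitz function in suitable affine coordinates. It divides $\mathbb P^n$ into two domains $U^+$ and $U^-$, each with boundary $M$.

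A continuous function $f$ on $M$ is *CR* if $\int_M f\,\bar\partial\varphi=0$ for all smooth $(n,n-2)$-forms $\varphi$. It *extends to* $U^\pm$ if it is the restriction of a function in $\mathcal O(U^\pm)\cap C(\overline{U^\pm})$. The Hartogs–Bochner problem asks whether all CR functions extend to one of the two sides.

### Previous results

* Sarkis [S1] and Dwilewicz–Merker [DM] gave a positive answer when $M$ is $C^2$ and *globally minimal*, that is, a single CR orbit. Dwilewicz and Merker asked whether this hypothesis can be removed. They also conjectured that it always holds for smooth $M$.
* Sarkis [S2] gave a positive answer for $C^1$ CR functions when $M$ is $C^2$ and has at most one open CR orbit. (The preprint version states this without the orbit hypothesis. The published theorem includes it.)
* Henkin and Iordan [HI] treated Lipschitz $M$ when one side contains a weakly pseudoconcave domain with smooth boundary.
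* For $n\ge3$ there is no Levi-flat hypersurface in $\mathbb P^n$ that is real analytic (Lins Neto [LN]), smooth (Siu [Si]) or Lipschitz (Cao–Shaw [CS]). Lins Neto also excluded exceptional minimal sets of codimension one holomorphic foliations of $\mathbb P^n$, $n\ge3$. These statements do not cover a general lamination occupying only part of $M$.

### New results

Call a nonempty compact set $L\subset M$ *laminated* if each of its points lies on a germ of a smooth complex hypersurface contained in $L$.

**Theorem A.** *Let $M\subset\mathbb P^n$, $n\geq 2$, be any compact connected Lipschitz hypersurface. There is a side of $M$ to which every continuous CR function on $M$ extends. All holomorphic functions on the other side that are continuous up to $M$ are constant. More precisely:*

*(a) If $M$ has no laminated subset, then one side carries no nonconstant holomorphic function at all, and every continuous CR function extends to the other side.*

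*(b) If $M$ has a laminated subset, then every continuous CR function on $M$ is constant.*

*(c) If $n\ge3$, then $M$ has no laminated subset.*

Part (c) comes from the next theorem, which needs no transverse regularity beyond continuity.

**Theorem B.** *Every nonempty compact lamination in $\mathbb P^n$ by complex manifolds of dimension $k>n/2$ consists of a single compact leaf.*

If $M$ is $C^2$ and not globally minimal, the union of its non-open CR orbits is laminated (see [S2]). Theorem A therefore gives the following.

**Corollary C.** *A compact connected $C^2$ hypersurface in $\mathbb P^n$ is globally minimal if $n\ge3$. The same holds for $n=2$ if the hypersurface carries a nonconstant continuous CR function.*

Thus the extension question of [DM] is settled in all dimensions, and the global minimality conjecture is settled for $n\ge3$. We do not decide whether case (b) occurs in $\mathbb P^2$. The main new step, Proposition 4.1, makes the extension theorem independent of that problem.

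### Results used

Besides textbook facts, we use three published theorems.

**(T1)** (Chirka [Ch], extending Trépreau [Tr].) Let $\Gamma\subset\mathbb C^n$ be the graph of a continuous real function over a convex domain $D\subset\mathbb C^{n-1}\times\mathbb R$, and let $p\in\Gamma$. Suppose each component of $(D\times\mathbb R)\setminus\Gamma$ carries a holomorphic function that does not extend holomorphically to a neighbourhood of $p$. Then $p$ lies on an $(n-1)$-dimensional holomorphic graph contained in $\Gamma$.

**(T2)** (Fujita [Fu], Takeuchi [Ta].) A noncompact, connected, locally pseudoconvex unramified Riemann domain over $\mathbb P^n$ is Stein.

**(T3)** (Brown [Br].) The boundary of a compact topological manifold has a collar.

Distances in $\mathbb P^n$ and the norm $\|\cdot\|$ refer to the Fubini–Study metric. Complex hypersurfaces are always nonsingular.

## 2. Complex hypersurfaces in $M$

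Write affine coordinates as $(z,w)\in\mathbb C^{n-1}\times\mathbb C$, with $w=u+iv$. A *box* is a set
$$Q=\{|z|<r,\ |u|<4Kr,\ |v|<20K^2r\}$$
in which $U^\pm=\{\pm(v-h(z,u))>0\}$, where $h(0)=0$ and
$$|h(z,u)-h(z',u')|\le K(|z-z'|+|u-u'|).$$
We fix $K\ge1$ so large that every point of $M$ is the centre of a box. Note that $|h|\le5K^2r$ and that $U^\pm\cap Q$ are connected. If $p\in M\cap Q$ and $t>0$ is small, then $p+tQ$ is a box centred at $p$.

**Lemma 2.1.** *Let $Q$ be a box.*

*(i) A complex hypersurface in $M\cap Q$ is locally a graph $w=\phi(z)$ with $|d\phi|\le K$.*

*(ii) Suppose $M\cap Q$ contains the graphs of holomorphic functions $\phi_0,\phi_1$ over a connected open set. Then $s=\phi_1-\phi_0$ satisfies $|\operatorname{Im}s|\le K|\operatorname{Re}s|$, and either $s\equiv0$ or $\operatorname{Re}s$ has no zeros.*

*(iii) If $L$ is laminated, each point of $L\cap\frac12Q$ lies on a unique holomorphic graph $w=\phi(z)$ over $\{|z|<r\}$ contained in $L\cap Q$. It satisfies $|\operatorname{Re}\phi|\le\frac72Kr$.*

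*(iv) $M$ contains no compact complex hypersurface.*

*Proof.* (i) A tangent vector $(\xi,\sigma)$ of the hypersurface satisfies $|\operatorname{Im}\sigma|\le K(|\xi|+|\operatorname{Re}\sigma|)$. Multiplying it by a unimodular number so that $\sigma$ becomes imaginary gives $|\sigma|\le K|\xi|$.

(ii) The inequality is the Lipschitz condition. It shows that the image of $s$ contains no neighbourhood of $0$. Now apply the open mapping theorem.

(iii) Let $\phi$ be the germ at $z_0$ through the given point. Consider the balls $B_t=(1-t)z_0+\{|z|<tr\}$, $0<t\le1$. Take the largest $t$ such that $\phi$ extends to $B_t$ with graph in $L\cap Q$. By (i), $\phi$ is $K$-Lipschitz, so $|\operatorname{Re}\phi|\le\frac72Kr$.

Suppose $t<1$. Then $\phi$ extends continuously to $\overline{B_t}$, with graph in $L\cap Q$. For $z_1\in\partial B_t$, let $\phi_1$ define a graph in $L$ through $(z_1,\phi(z_1))$, over a small ball $B'$ centred at $z_1$. Put $s=\phi-\phi_1$ on $B_t\cap B'$.

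If $s\not\equiv0$, then by (ii), after a change of sign, $s$ takes values in the sector $|\arg s|\le\arctan K$. For $\beta>1$ close to $1$, the function $\operatorname{Re}(s^\beta)$ is then positive, harmonic and $O(|z-z_1|^\beta)$. This contradicts Hopf's lemma. So each $\phi_1$ continues $\phi$. These continuations glue, since the intersection of two overlapping balls $B'$ meets $B_t$. This contradicts the choice of $t$. Uniqueness follows from (ii).

(iv) Suppose $Z\subset M$ is a compact complex hypersurface, of degree $d$. By (T3) applied to $\overline{U^+}$, the inclusion $Z\to\mathbb P^n$ is homotopic to a map into $U^+$. The bundle $\mathcal O(d)$ is trivial on $\mathbb P^n\setminus Z\supset U^+$. Hence it is topologically trivial on $Z$. This is impossible, because it is ample and $\dim Z\ge1$. ∎

We call the graphs in (iii) the *plaques* of $L$ in $Q$. By (ii) and Montel's theorem, they are disjoint, are ordered by $\operatorname{Re}\phi$, and depend continuously on the point of $L\cap\frac12Q$ through which they pass. So a laminated set is a lamination in the usual sense, recalled in Section 6.

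## 3. Cauchy transforms and the jump formula

This material is classical. We include the form needed for Lipschitz $M$.

Put $\mu=\bar\partial\mathbf 1_{U^+}$. Then $f$ is CR exactly when $\bar\partial(f\mu)=0$. In a box,
$$\mu=\sum_j\mu_j\,d\bar z_j+\mu_w\,d\bar w .$$
Here $\mu_j$ and $\mu_w$ are measures on $M$, with the bounded densities $-h_{\bar z_j}$ and $\frac i2(1+ih_u)$ with respect to Lebesgue measure in $(z,u)$.

Let $g$ be bounded and continuous on $M\cap Q$, and zero for $|u|$ near $4Kr$. Let $M_z$ be the slice of $M\cap Q$ over $z$, oriented by increasing $u$. Define
$$\mathcal Cg(z,w)=\frac1{2\pi i}\int_{M_z}\frac{g(z,\tau)}{\tau-w}\,d\tau .$$
This is the convolution of $g\mu_w$ with $1/(\pi w)$ in the variable $w$. It is locally integrable on $\{|z|<r\}\times\mathbb C$, continuous off the support of $g$, and satisfies $\partial_{\bar w}\mathcal Cg=g\mu_w$.

As $t\downarrow0$,
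$$\mathcal Cg(z,w+it)-\mathcal Cg(z,w-it)\longrightarrow g(z,w)\quad\text{locally uniformly on }M\cap Q. \tag{3.1}$$
Indeed, the kernel of the difference is $\frac{t}{\pi((\tau-w)^2+t^2)}$. By the Lipschitz condition it is $O\big(t/(|\tau-w|^2+t^2)\big)$, and its integral over $M_z$ tends to $1$ locally uniformly.

If $g$ is CR, then $\partial_{\bar z_j}(g\mu_w)=\partial_{\bar w}(g\mu_j)$. Convolving with $1/(\pi w)$ gives
$$\bar\partial\,\mathcal Cg=g\mu. \tag{3.2}$$

We say that $g^\pm\in\mathcal O(U^\pm)$ *extends across* $p\in M$ if, for some neighbourhood $V$ of $p$, it agrees on $V\cap U^\pm$ with a function in $\mathcal O(V)$.

**Lemma 3.1.** *Let $f$ be a continuous CR function on $M$. Then $f$ is holomorphic on every complex hypersurface in $M$. Moreover, there are $f^\pm\in\mathcal O(U^\pm)$ with the following properties.*

*(i) If one of $f^+,f^-$ is constant, then $f$ extends to the opposite side.*

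*(ii) If $f$ is constant near $p\in M$, then both $f^+$ and $f^-$ extend across $p$.*

*Proof.* Since $H^{0,1}(\mathbb P^n)=0$, there is a distribution $F$ with $\bar\partial F=f\mu$. Put $f^\pm=F|_{U^\pm}$. If $f=c$ near $p$, then $F-c\mathbf 1_{U^+}$ is holomorphic near $p$. This proves (ii).

Let $p\in M\cap Q$, and let $\chi(u)$ be a cutoff function equal to $1$ near $u(p)$. The computation giving (3.2) shows that $F_1=F-\mathcal C(\chi f)$ satisfies
$$\partial_{\bar w}F_1=(1-\chi)f\mu_w,\qquad \partial_{\bar z_j}F_1=(1-\chi)f\mu_j+\frac1{\pi w}*(\chi_{\bar w}f\mu_j).$$
The right sides are bounded functions near $p$. So $F_1$ is continuous near $p$ by elliptic regularity. Now (3.1) gives
$$f^+(z,w+it)-f^-(z,w-it)\longrightarrow f(z,w)$$
locally uniformly on $M\cap Q$. This implies (i) and the first assertion. ∎

## 4. A uniqueness theorem near a laminated set

**Proposition 4.1.** *Let $L\subset M$ be laminated, and let $f$ be a continuous CR function on $M$ that vanishes on $L$. Then $f$ vanishes on a neighbourhood in $M$ of some point of $L$.*

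The idea is to cut $f$ off to the thin strip between two plaques and take its Cauchy transform. This transform is almost independent of the box. The curvature of $\mathbb P^n$ lets us follow the strip to places where it is arbitrarily thin, while keeping the transform bounded below. That contradicts the continuity of $f$ unless the transform is zero.

We may assume $|f|\le1$. Fix finitely many boxes $Q$ such that the sets $\frac18Q$ cover $M$. In this section all constants, including those implicit in $O(\cdot)$ and $\asymp$, depend only on these boxes.

### Strips

Take two distinct plaques $S_j=\{w=\phi_j(z)\}$, $j=0,1$, in one of the fixed boxes $Q$. The *strip* $G$ is the part of $M\cap Q$ where $u$ lies strictly between $\operatorname{Re}\phi_0$ and $\operatorname{Re}\phi_1$. The box and the ordered pair of plaques are part of its data. Put
$$s=\phi_1-\phi_0,\qquad \varepsilon=|s(0)|,\qquad \lambda=\frac{w-\phi_0(z)}{s(z)},\qquad \delta=\frac1{\|d\lambda\|},\qquad R=2K.$$
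We call $\varepsilon$ the *width*. On $G$ we have $|\lambda|\le R$, and the slice $G_z$ has length at most $R|s(z)|$.

Apply Lemma 2.1(ii), Harnack's inequality for $|\operatorname{Re}s|$, and Cauchy's estimates. They show that on $\{|z|\le\frac34r\}$ we have $|s|\asymp\varepsilon$, the first two derivatives of $s$ are $O(\varepsilon)$, and those of $\phi_0$ are $O(1)$.

We use $(z,\lambda)$ as coordinates on the region $\{|z|\le\frac34r,\ |\lambda|\le5R\}$. The identity $s\,d\lambda=dw-d\phi_0-\lambda\,ds$ shows that in this region
$$\delta\asymp\varepsilon,\qquad|\nabla_z\log\delta|=O(1),\qquad|\nabla_\lambda\log\delta|=O(\varepsilon). \tag{4.1}$$

In standard affine coordinates $\zeta$, the norm of a form $\alpha=\sum\alpha_j\,d\zeta_j$ is given by
$$\|\alpha\|^2=(1+|\zeta|^2)\Big(\sum|\alpha_j|^2+\Big|\sum\zeta_j\alpha_j\Big|^2\Big).$$
Hence $i\partial\bar\partial\log\|d\lambda\|^2\ge i\partial\bar\partial\log(1+|\zeta|^2)$. Restricting to the graphs $\lambda=\text{const}$, we find that $\Delta_z(-\log\delta)$ is bounded below by a positive constant. By (4.1), we can fix $\eta\in(0,\frac14]$ and $c_0>0$ such that, in the same region,
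$$\Delta_z(-\delta^\eta)=\eta\delta^\eta\big(\Delta_z(-\log\delta)-\eta|\nabla_z\log\delta|^2\big)\ge c_0\varepsilon^\eta. \tag{4.2}$$
Passing from $-\log\delta$ to $-\delta^\eta$ is the Diederich–Fornæss device, used in $\mathbb P^n$ by Ohsawa and Sibony [OS].

The function $f\mathbf 1_G$ is continuous on $M\cap Q$. It is CR by a standard cutoff argument (compare [ChS]). Namely, approximate $\mathbf 1_G$ by smooth functions $\chi_t(z,u)$ whose gradients are $O(1/t)$ and are supported, on $M$, within distance $O(t)$ of $S_0\cup S_1$. That part of $M$ has area $O(t)$, and $f=o(1)$ there. Hence
$$\bar\partial(\chi_tf\mu)=f\,\bar\partial\chi_t\wedge\mu\to0 .$$

Put $\Phi=\mathcal C(f\mathbf 1_G)$. By (3.2),
$$\bar\partial\Phi=f\mathbf 1_G\,\mu. \tag{4.3}$$
So $\Phi$ is holomorphic off $\overline G$, in particular where $|\lambda|>R$. It tends to $0$ as $w\to\infty$. Estimating the Cauchy integral directly gives
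$$|\Phi(z,w)|\le\sup_{G_z}|f|\le1\qquad\text{if }|\lambda|\ge\tfrac32R. \tag{4.4}$$

### Passing from one box to the next

A *marked strip* is a strip together with a point $x\in\frac14Q$ such that $\frac32R\le|\lambda(x)|\le5R$ and $\Phi(x)\ne0$. For a parameter $A\ge1$, put
$$\Psi=\log|\Phi|-A\delta^\eta .$$

**Lemma 4.2.** *There are constants $c_1,C_1>0$ and $d_0\in(0,1]$, independent of $A\geq1$, with the following property. Let $(G,x)$ be a marked strip with $2R\le|\lambda(x)|\le4R$ and $\delta(x)\le d_0$. Then there is a marked strip $(\tilde G,\tilde x)$ with*
$$\big||\tilde\lambda(\tilde x)|-|\lambda(x)|\big|\le C_1\delta(x),\qquad \tilde\Psi(\tilde x)\ge\Psi(x)+c_1A\,\delta(x)^\eta .$$

*Proof.* By (4.1), taking $d_0$ small makes $\varepsilon$ as small as we need.

*Step 1: move along $\lambda=\lambda(x)$.* Let $z_0=z(x)$. On this level set $\log|\Phi|$ is subharmonic in $z$. By (4.2), so is $\Psi-cA\varepsilon^\eta|z-z_0|^2$ for some constant $c>0$. The maximum principle gives a point $x'=(z',w')$ with $|z'-z_0|=r/4$ and
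$$\lambda(x')=\lambda(x),\qquad\Psi(x')\ge\Psi(x)+c'A\varepsilon^\eta, \tag{4.5}$$
where $c'>0$ is a constant.

*Step 2: describe the strip in a new box.* The points $p=(z',\phi_0(z'))$ and $q=(z',\phi_1(z'))$ are within $O(\varepsilon)$ of $x'$. Choose one of the fixed boxes $\tilde Q$ with $p\in\frac18\tilde Q$. Let $\tilde S_0$ and $\tilde S_1$ be its plaques through $p$ and $q$.

Since $|z'|<r/2$ and $|\operatorname{Re}\phi_0|\le\frac72Kr$, there is a ball $B\subset Q\cap\tilde Q$ centred at $p$, of constant radius, on which $|z|\le\frac34r$ and $|\tilde z|\le\frac34\tilde r$. We will shrink $B$ finitely many times by constant factors.

The part of $S_j$ over a small ball of constant radius about $z'$ is a connected complex hypersurface in $M\cap\tilde Q$ that meets $\tilde S_j$. By Lemma 2.1(i) and (ii), it lies in $\tilde S_j$. The same holds with the boxes interchanged. So we may assume
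$$S_j\cap B=\tilde S_j\cap B\qquad(j=0,1).$$
In particular, $\tilde S_0$ and $\tilde S_1$ bound a strip $\tilde G$ of width $\tilde\varepsilon\asymp\operatorname{dist}(p,S_1)\asymp\varepsilon$.

Take a box $P=p+tQ\subset\frac12B$, with $t$ constant. The plaques $S_0,S_1$ cut $M\cap P$ into three connected pieces, and $\mathbf 1_{\tilde G}$ is constant on each. The two outer pieces contain points at distance $\asymp1$ from $S_0$, whereas $\tilde G\cap P$ lies within $O(\varepsilon)$ of $S_0$. Since $\tilde G\cap P$ is nonempty, it must be the middle piece $G\cap P$. After shrinking $B$,
$$G\cap B=\tilde G\cap B. \tag{4.6}$$

*Step 3: compare $\lambda$ and $\delta$.* After shrinking $B$, both $|\lambda|$ and $|\tilde\lambda|$ are comparable on $B$ to $\operatorname{dist}(\cdot,S_0)/\varepsilon$. So $b=\tilde\lambda/\lambda$ is holomorphic on $B$, with $|b|\asymp1$ and $b(q)=1$. By Cauchy's estimates, $db=O(1)$ on $\frac12B$. Hence $b(x')=1+O(\varepsilon)$. Using $d\tilde\lambda=b\,d\lambda+\lambda\,db$, we obtain
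$$\tilde\lambda(x')=\lambda(x')+O(\varepsilon),\qquad\tilde\delta(x')=\delta(x')(1+O(\varepsilon)). \tag{4.7}$$

*Step 4: compare the Cauchy transforms.* By (4.3) and (4.6), $\tilde\Phi-\Phi$ extends holomorphically to all of $B$. Consider the circle
$$\gamma=\{z=z',\ |w-w'|=\sqrt\varepsilon\}.$$
The function $\Phi(z',\cdot)$ is holomorphic on and outside $\gamma$ and vanishes at infinity. So its mean over $\gamma$ is zero. Therefore $\tilde\Phi(x')-\Phi(x')$ is the mean of $\tilde\Phi$ over $\gamma$. For some $y\in\gamma$ we then have
$$|\Phi(x')|\le|\tilde\Phi(x')|+|\tilde\Phi(y)|.$$

By Step 3, $|\tilde\lambda(y)|\asymp\varepsilon^{-1/2}$. On the line $\tilde z=\tilde z(y)$, the function $\tilde\lambda\tilde\Phi$ is holomorphic for $|\tilde\lambda|>R$, including at infinity. The maximum principle gives a point $y'$ on this line with
$$|\tilde\lambda(y')|=|\tilde\lambda(x')|,\qquad|\tilde\Phi(y)|\le C\sqrt\varepsilon\,|\tilde\Phi(y')|.$$
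Let $\tilde x$ be whichever of $x'$ and $y'$ gives the larger value of $|\tilde\Phi|$. Then
$$0<|\Phi(x')|\le(1+C\sqrt\varepsilon)\,|\tilde\Phi(\tilde x)|.$$

The point $\tilde x$ is within $O(\sqrt\varepsilon)$ of $p$, so it lies in $\frac14\tilde Q$. By (4.7), $|\tilde\lambda(\tilde x)|=|\lambda(x)|+O(\varepsilon)$. Thus $(\tilde G,\tilde x)$ is a marked strip, and the first inequality of the lemma holds.

Since $\tilde z(\tilde x)-\tilde z(x')=O(\sqrt\varepsilon)$, estimates (4.1) and (4.7) give $\tilde\delta(\tilde x)=\delta(x')(1+O(\sqrt\varepsilon))$. Together with (4.5), this yields
$$\tilde\Psi(\tilde x)\ge\Psi(x)+c'A\varepsilon^\eta-C\varepsilon^{1/2}-CA\varepsilon^{\eta+1/2}.$$
As $A\ge1$ and $\eta\le\frac14$, the two error terms total at most $\frac12c'A\varepsilon^\eta$ once $\varepsilon$ is below a constant independent of $A$. ∎

### The iteration

**Lemma 4.3.** *There is $\varepsilon_0>0$ such that, for every strip of width less than $\varepsilon_0$, the function $\Phi$ vanishes on $\frac14Q\cap\{|\lambda|=3R\}$.*

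*Proof.* Suppose $\Phi(x_0)\ne0$ at such a point, and put $\delta_0=\delta(x_0)$. We take $\varepsilon_0$ so small that (4.1) forces
$$2^{1/\eta}\delta_0\le d_0,\qquad 2C_1\delta_0^\eta/c_1\le R.$$
Then choose $A\ge1$ with $\log|\Phi(x_0)|\ge-A\delta_0^\eta$.

Apply Lemma 4.2 repeatedly. Write $\lambda_k,\delta_k,\Phi_k,\Psi_k$ for the values at the $k$-th marked point. If $k$ steps have been made, then by (4.4),
$$-A\delta_k^\eta\ \ge\ \Psi_k\ \ge\ -2A\delta_0^\eta+c_1A\sum_{j<k}\delta_j^\eta .$$
Therefore
$$\delta_k^\eta+c_1\sum_{j<k}\delta_j^\eta\le2\delta_0^\eta. \tag{4.8}$$
It follows that $\delta_k\le d_0$ and that
$$\big||\lambda_k|-3R\big|\le C_1\sum_{j<k}\delta_j\le C_1\sum_{j<k}\delta_j^\eta\le R.$$
So Lemma 4.2 applies again, and the construction continues indefinitely.

By (4.8), $\delta_k\to0$, so the widths of the strips tend to zero. Since $f$ is uniformly continuous and vanishes on $L$, (4.4) gives $\Phi_k\to0$. This contradicts $\log|\Phi_k|\ge\Psi_k\ge\Psi_0>-\infty$. ∎

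*Proof of Proposition 4.1.* By Lemma 2.1(iv), there is a point $p\in L$ near which $L$ is not a complex hypersurface. Choose a fixed box with $p\in\frac18Q$. Then a sequence of distinct plaques converges to the plaque through $p$.

Take three plaques far along this sequence. The outer two bound a strip $G$ of width less than $\varepsilon_0$, and for $z$ near $z(p)$ the circle $\{|\lambda|=3R\}$ over $z$ lies in $\frac14Q$. For these $z$, Lemma 4.3 and the identity theorem give $\Phi(z,\cdot)=0$ on the connected set $\mathbb C\setminus\overline{G_z}$. By (3.1), $f=0$ on $G_z$. Thus $f$ vanishes near the point of the middle plaque over $z(p)$. ∎

## 5. Proof of Theorem A, except part (c)

Given $g^\pm\in\mathcal O(U^\pm)$, let $M^\pm$ be the open subset of $M$ consisting of the points across which $g^\pm$ extends. Put
$$\Sigma(g^+,g^-)=M\setminus(M^+\cup M^-).$$

**Lemma 5.1.** *The compact set $\Sigma=\Sigma(g^+,g^-)$ is empty or laminated.*

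*Proof.* Let $p\in\Sigma$, and let $Q=D\times(-a,a)$ be a box centred at $p$. Solve the Cousin problem for the cover $\{v>a/2\}$, $\{v<a\}$ of the convex domain $D\times\mathbb R$. This gives $g^+=g_1-g_2$ on the overlap, with $g_1$ holomorphic on the first set and $g_2$ on the second.

The functions $g^++g_2$ and $g_1$ glue to a holomorphic function on $\{v>h\}$ that does not extend across $p$. The same construction works on $\{v<h\}$. By (T1), there is a connected complex hypersurface $S\subset M$ through $p$.

To prove $S\subset\Sigma$, it suffices to show that $S\cap M^+$ and $S\cap M^-$ are closed in $S$. We treat $M^+$. Take a box centred at a limit point $p_0\in S$ of $S\cap M^+$. Write $S=\{w=\phi(z)\}$ near $p_0$, and put $g(z,\zeta)=g^+(z,\phi(z)+\zeta)$.

For a fixed small $\rho$, the function $g$ is holomorphic where $|z|<2\rho$, $\zeta$ is small and $\operatorname{Im}\zeta>K|\operatorname{Re}\zeta|$. It also extends to a neighbourhood of $B'\times\{|\zeta|\le2\sigma\}$, for some closed ball $B'\subset\{|z|<\rho/2\}$ and some $\sigma>0$.

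For small $t>0$, expand $g=\sum a_k(z)(\zeta-it)^k$. Cauchy's estimates give
$$|a_k|\le C_t(4K/t)^k\ \text{ on }\{|z|\le\rho\},\qquad|a_k|\le C_t\sigma^{-k}\ \text{ on }B'.$$
Apply the two-constants theorem to $\log|a_k|$. There is $\theta\in(0,1)$, independent of $t$, such that the series converges locally uniformly for
$$|z|<\rho/2,\qquad|\zeta-it|<(t/4K)^{1-\theta}\sigma^\theta .$$
This radius exceeds $2t$ when $t$ is small. So the sum is holomorphic near $(0,0)$, and it agrees with $g$ in the sector. Since $U^+$ meets small boxes about $p_0$ in connected sets, $p_0\in M^+$. ∎

The next lemma is essentially the known case of the theorem [S1, DM].

**Lemma 5.2.** *If $\Sigma(g^+,g^-)$ is empty, then $g^+$ or $g^-$ is constant.*

*Proof.* For $p\in M^+$, choose a ball $B(p,3r_p)$ to which $g^+$ extends. If $B(p,r_p)$ meets $B(q,r_q)$ and $r_q\le r_p$, then $B(q,r_q)\subset B(p,3r_p)$, and the two extensions agree on $B(q,r_q)$. Thus $g^+$ extends to a domain $W^+\supset U^+\cup M^+$. Likewise, $g^-$ extends to a domain $W^-\supset U^-\cup M^-$.

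These two domains cover $\mathbb P^n$. Since $H_1(\mathbb P^n)=0$, the Mayer–Vietoris sequence shows that $W^+\cap W^-$ is connected.

Suppose $g^+$ is nonconstant. Its domain of existence over $\mathbb P^n$ is noncompact and locally pseudoconvex, hence Stein by (T2). It contains a copy of $W^+$. The compact set $\mathbb P^n\setminus W^-$ lies in $W^+$ and has connected complement there. By Hartogs' theorem in Stein manifolds, $g^-|_{W^+\cap W^-}$ extends to $W^+$. So $g^-$ extends to $\mathbb P^n$ and is constant. ∎

*Proof of (a).* By Lemmas 5.1 and 5.2, the two sides cannot both carry nonconstant holomorphic functions. Say $\mathcal O(U^-)=\mathbb C$. By Lemma 3.1(i), every continuous CR function extends to $U^+$. ∎

*Proof of (b).* Let $f$ be a continuous CR function. We first claim:

$(*)$ *Every laminated set $L$ contains a point near which $f$ is constant on $M$.*

Indeed, let $c$ be a value of $f|_L$ of maximal modulus. By Lemma 3.1 and the maximum principle, $L\cap\{f=c\}$ is laminated. Apply Proposition 4.1 to this set and to $f-c$.

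Let $f^\pm$ be as in Lemma 3.1. If $\Sigma(f^+,f^-)$ were nonempty, it would be laminated, and $(*)$ would contradict Lemma 3.1(ii). So it is empty. By Lemmas 5.2 and 3.1(i), $f$ has an extension $g$ to one side.

By hypothesis $M$ has a laminated subset. So $(*)$ shows that $f$ equals a constant $c$ on an open piece of $M$. Extend $g-c$ by zero across this piece. Radó's theorem shows that the result is holomorphic near the piece. Hence $g\equiv c$, and $f$ is constant. ∎

The opening assertions of Theorem A follow at once in case (a). In case (b), constants extend to either side. Moreover, if $g\in\mathcal O(U^\pm)\cap C(\overline{U^\pm})$, then $g|_M$ is locally a uniform limit of the holomorphic translates $g(z,w\pm it)$. So $g|_M$ is CR, hence constant, and $g$ is constant by the maximum principle.

## 6. Laminations of dimension greater than $n/2$

A *lamination* of a compact set $L\subset\mathbb P^n$ by complex $k$-manifolds is given by an atlas of flow boxes. These are homeomorphisms from products $\mathbb B^k\times T$ onto open subsets of $L$ that are holomorphic embeddings on each plaque $\mathbb B^k\times\{t\}$. The transition maps must locally preserve plaques. By Cauchy's estimates, all derivatives along plaques are jointly continuous. Leaves carry their manifold topology and are complete in the induced metric.

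Theorem B is a noncompact analogue of the Fulton–Hansen theorem that an immersed projective manifold of dimension greater than $n/2$ is embedded [FH]. The index estimate below is of the type used by Frankel [Fr] and Schoen–Wolfson [SW], and applied to Levi-flat manifolds by Ni–Wolfson [NW]. We apply it to pairs of points on a possibly noncompact leaf.

Let $k>n/2$. Let $\hat L\subset S^{2n+1}$ be the preimage of $L$ under the Hopf map. Its leaves are the circle bundles $\hat S$ over the leaves $S$ of $L$. On the compact real lamination $Y=\hat L\times\hat L$, consider
$$E(p,q)=|p-q|^2=2-2\operatorname{Re}\langle p,q\rangle .$$

**Lemma 6.1.** *At a leafwise critical point with $E>0$, the leafwise Hessian of $E$ has at least two negative eigenvalues.*

*Proof.* The tangent space at $p$ to its leaf in $\hat L$ is $\mathbb R\,ip\oplus H_p$, where $H_p\subset p^\perp$ is a complex subspace of dimension $k$. At a critical point, $a=\langle p,q\rangle$ is real, $H_p\perp q$ and $H_q\perp p$. Also $a<1$.

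If $q=-p$, then $E(p',q)=4-|p'-p|^2$, and the claim is clear. Otherwise $p$ and $q$ are linearly independent over $\mathbb C$. Both $H_p$ and $H_q$ lie in the $(n-1)$-dimensional space $\{p,q\}^\perp$. So $H=H_p\cap H_q$ has complex dimension $m\ge2k-n+1\ge2$.

Lift the two plaques to the affine hyperplanes $p+p^\perp$ and $q+q^\perp$. We obtain holomorphic germs, defined for $\xi\in H$,
$$P(\xi)=p+\xi+P_2(\xi)+\cdots,\qquad P'(\xi)=q+\xi+P_2'(\xi)+\cdots,$$
with $P_2$ and $P_2'$ quadratic. Both $|P|^2$ and $|P'|^2$ equal $1+|\xi|^2+O(|\xi|^3)$. Therefore
$$E\Big(\frac P{|P|},\frac{P'}{|P'|}\Big)=E(p,q)-2(1-a)|\xi|^2-2\operatorname{Re}\beta(\xi)+O(|\xi|^3),$$
where $\beta=\langle P_2,q\rangle+\langle P_2',p\rangle$ is a complex quadratic form. Writing $\beta$ as a sum of squares shows that $\operatorname{Re}\beta\ge0$ on a real subspace of dimension $m$. The Hessian is negative definite on that subspace. ∎

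**Lemma 6.2.** *For every leaf $W$ of $Y$ and every $\epsilon>0$, the set $W\cap\{E<\epsilon\}$ is path-connected in the leaf topology.*

*Proof.* Let $a$ and $b$ be points of this set. Let $c$ be the infimum of the numbers $t$ such that $a$ and $b$ can be joined in $W\cap\{E<t\}$. We suppose $c\ge\epsilon$ and derive a contradiction.

*Local claim.* Each $x\in Y$ with $E(x)=c$ has arbitrarily small product neighbourhoods $V$ with the following property. There is $\theta>0$ such that $\Pi\cap\{E<t\}$ is nonempty and path-connected, for every plaque $\Pi$ of $V$ and every $t\ge c-\theta$.

If $x$ is not critical, choose leaf coordinates $(y,y')\in[-\rho,\rho]\times D$ centred at $x$, with $D$ a ball, such that $\partial E/\partial y>0$ throughout $V$. Let $F$ be the face $\{y=-\rho\}$ of a plaque.

If $x$ is critical, Lemma 6.1 gives leaf coordinates $(y,y')\in\{y\in\mathbb R^2:|y|\le\rho\}\times D$ centred at $x$ such that $E$ is strictly concave in $y$ throughout $V$. Let $F=\{|y|=\rho\}$.

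In both cases $F$ is connected, and $E<c$ on $F\cap\{y'=0\}$ in the plaque of $x$. After shrinking $D$ and the transversal, we have $E<c-\theta$ on $F$ in every plaque, for some $\theta>0$. Every point of a plaque is joined to $F$ by a segment along which $E$ does not increase. This proves the claim.

Cover the compact set $\{E=c\}$ by the interiors of finitely many such neighbourhoods. There is $\ell>0$ such that, for every $x$ near $\{E=c\}$, the leafwise ball of radius $\ell$ about $x$ lies in a plaque of one of them. Apply the claim again, with neighbourhoods whose plaques have leafwise diameter less than $\ell/3$. By compactness we obtain $\theta>0$ such that $E(a),E(b)<c-\theta$, and such that whenever $|E(x)-c|\le\theta$:

1. some point within leafwise distance $\ell/3$ of $x$ has $E<c-\theta$;
2. any two points with $E<c-\theta$ in the leafwise $\ell$-ball about $x$ can be joined in their leaf inside $\{E<c-\theta\}$.

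Take a path from $a$ to $b$ in $W\cap\{E<c+\theta\}$. Divide it at points $a=x_0,\dots,x_N=b$ into arcs of leafwise diameter less than $\ell/3$. If $E(x_j)<c-\theta$, put $x_j'=x_j$. Otherwise choose $x_j'$ by property 1.

If the arc from $x_j$ to $x_{j+1}$ lies in $\{E<c-\theta\}$, it joins $x_j'$ to $x'_{j+1}$ there. If not, it contains a point $x$ with $|E(x)-c|\le\theta$. Both $x_j'$ and $x_{j+1}'$ are within $2\ell/3$ of $x$, so property 2 joins them.

Thus $a$ and $b$ are joined in $W\cap\{E<c-\theta\}$. This contradicts the definition of $c$. ∎

*Proof of Theorem B.* Let $S$ be a leaf, with intrinsic distance $d_S$. By compactness of $L$, small leafwise balls are uniformly embedded. So there are $\rho,\kappa>0$ such that $d_S(x,y)=\rho$ implies $\operatorname{dist}(x,y)\ge\kappa$. Choose $\epsilon>0$ such that $E(p,q)<\epsilon$ implies $\operatorname{dist}([p],[q])<\kappa$.

By Lemma 6.2, the set $(\hat S\times\hat S)\cap\{E<\epsilon\}$ is connected. On it, the continuous function $d_S([p],[q])$ takes the value $0$ and omits the value $\rho$. Hence
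$$p,q\in\hat S,\quad|p-q|^2<\epsilon\quad\Longrightarrow\quad d_S([p],[q])<\rho .$$
The sphere is covered by finitely many sets of diameter less than $\sqrt\epsilon$. So $S$ is covered by finitely many intrinsic balls of radius $\rho$. Being complete, $S$ is compact.

Every leaf is therefore a projective submanifold of dimension $k$. Any two of these meet, since $2k\ge n$. So there is only one leaf. ∎

*Proof of Theorem A(c).* If $n\ge3$, then $n-1>n/2$. By Theorem B, a laminated subset of $M$ would be a compact complex hypersurface. Lemma 2.1(iv) excludes this. ∎

## 7. Some regularity of $M$ is necessary

Theorem A fails for general complementary domains with connected common boundary.

On $\mathbb C^n\subset\mathbb P^n$, put $\psi=\log(1+|z|^2)$ and
$$U^\pm=\{(z,w):\ \pm\operatorname{Im}(we^{-i\psi})>0\}.$$
The complement of $U^+\cup U^-$ in $\mathbb P^n$ is connected and is the boundary of each of the two domains. It consists of the hyperplane at infinity and a nonsingular real-analytic hypersurface of $\mathbb C^n$.

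Define $g^\pm=1/(i+\log w)$ on $U^\pm$. We use the branch with $\arg w-\psi\in(0,\pi)$ on $U^+$, and the branch with $\arg w-\psi\in(\pi,2\pi)$ on $U^-$. Then
$$|i+\log w|\ge\max\big(\big|\log|w|\big|,\ 1+\psi\big).$$
So $g^\pm$ extends continuously to $\overline{U^\pm}$, with value $0$ on $\{w=0\}$ and at infinity. Both sides therefore carry nonconstant holomorphic functions that are continuous up to the boundary.
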